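# Compact symmetric spaces are spectrally isolated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Riemannian symmetric space is locally determined, among all Riemannian metrics, by its Laplace spectrum. For compact Lie groups this proves a conjecture of Gordon, Schueth and Sutton. The main ingredient is a solution of the tensor tomography problem for closed geodesics on compact symmetric spaces, for tensors of every order.

## 1. Introduction

Throughout, $(M,g_0)$ is a compact connected Riemannian symmetric space. It may be reducible, have flat directions, or fail to be simply connected.

We regard a symmetric tensor of order $m$ as a function on $TM$ that is a homogeneous polynomial of degree $m$ on each fibre. Let $X$ be the geodesic vector field. A tensor $f$ is *Killing* if $Xf=0$, and *potential* if $f=Xu$ for a tensor $u$. It has *zero energy* if its integral over every closed geodesic vanishes.

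Potential tensors have zero energy, and the tensor tomography problem asks for the converse. For $m=0$ this is injectivity of the Radon transform, studied by Helgason [He2] and, on compact Lie groups, by Ilmavirta [I2]. For $m=2$ the potential tensors are the Lie derivatives of $g_0$, and the problem is a linearization of the inverse spectral problem [GK, GG].

**Theorem A.** *There are $N\in\mathbb N$ and $\varepsilon>0$ with the following property. If $g$ is a smooth metric on $M$ with $\|g-g_0\|_{C^N}<\varepsilon$, and the Laplacians of $g$ and $g_0$ on functions have the same eigenvalues with multiplicity, then $g$ is isometric to $g_0$.*

Say that $M$ has a *factor of type $C_n$* if it is a Riemannian product $M_1\times M'$, where $M_1$ is simply connected with restricted root system $C_n$. Here $M'$ may be a point. For $n=1$ the spaces $M_1$ are the spheres $S^d$, $d\ge2$. For $n\geq2$ they are
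$$Sp(n),\quad Sp(n)/U(n),\quad Gr_n(\mathbb C^{2n}),\quad Gr_n(\mathbb H^{2n}),\quad SO(4n)/U(2n),$$
the complex quadrics of dimension at least three ($n=2$), and $E_7/E_6U(1)$ ($n=3$).

**Theorem B.** *Let $m\ge1$. Every smooth zero-energy tensor of order $m$ on $M$ is potential if and only if $M$ has no factor of type $C_n$ with $2n-1\le m$.*

In particular, every irreducible symmetric space of compact type other than a sphere is *infinitesimally rigid*: its zero-energy $2$-tensors are Lie derivatives of the metric. On a compact Lie group, tensor tomography holds in all orders unless some $Sp(n)$ is a direct factor.

**Previous results.** Spectral isolation was proved for round spheres by Tanno [Tan] and for flat metrics by Kuwabara [Ku]. Sharafutdinov [Sh] proved it for hyperbolic manifolds. Gordon, Schueth and Sutton [GSS] proved that bi-invariant metrics are isolated among *left-invariant* metrics, and conjectured that they are isolated among all metrics. Later work on symmetric spaces also restricts the competing metrics, for example to homogeneous ones [LR] or, for $\mathbb{CP}^n$, to Kähler ones [LX]. I know of no earlier proof of Theorem A for any irreducible space of rank at least two.

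Tensor tomography in all orders was known on tori [I1], on $\mathbb{RP}^n$ [BE] and on $\mathbb{CP}^n$ [EG]. In order two it was also known on the other projective spaces, by Tsukamoto [Ts]. Gasqui and Goldschmidt proved it in orders one and two on complex quadrics, many Grassmannians and certain products. Their book [GG] studies the general problem and describes the earlier work of Michel.

**Outline.** Section 3 proves Theorem B by invariant theory. Our construction of Killing tensors is inspired by Knop's work on moment maps [Kn]; see also Jentsch [Je]. Section 4 reduces Theorem A to a second-order problem, using heat invariants for compactness as in [Sh]. Sections 5 and 6 show that solutions of this problem have zero energy. This requires excluding cancellations in the wave trace, a difficulty discussed in [Su]. Section 7 treats sphere factors, where infinitesimal rigidity fails.

## 2. Notation

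Write $M=U/K$, where $U$ is the identity component of the isometry group. Let $\theta$ be the involution and $\mathfrak u=\mathfrak k_0\oplus\mathfrak p_0$ the corresponding decomposition. Let $\mathfrak a_0\subset\mathfrak p_0$ be maximal abelian, of dimension $r$. We write $G,K_{\mathbb C},\mathfrak g,\mathfrak k,\mathfrak p,\mathfrak a$ for the complexifications, and put $A=\exp\mathfrak a$ and $L=Z_G(\mathfrak a)$.

A vector has *weight* $\mu$ if each $x\in\mathfrak a$ acts on it by $i\mu(x)$. We identify $\mathfrak a_0$ with its dual. Let $\Sigma$ be the restricted root system, with multiplicities $m_\alpha$, Weyl group $W$, open chamber $\mathcal C$, and $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$. Put
$$\Gamma=\{v\in\mathfrak a_0:\exp v\in K\},\qquad \Lambda=\{\mu:\mu(\Gamma)\subset2\pi\mathbb Z\}.$$
We use the following standard facts [He1, Lo, Tak].

- The lattice $\Lambda$ is $W$-stable and contains $2\Sigma$. Moreover $\langle\mu,\alpha\rangle/|\alpha|^2\in\mathbb Z$ for $\mu\in\Lambda$ and $\alpha\in\Sigma$.
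- $M$ is determined by its universal cover and $\Gamma$. It is simply connected exactly when the vectors $2\pi\alpha/|\alpha|^2$ generate $\Gamma$.
- The closed geodesics are $t\mapsto u\exp(tv)K$, $0\le t\le1$, with $u\in U$ and $v\in\Gamma\setminus0$.
- $L^2(M)$ is a sum of inequivalent irreducible modules $V_\nu$, indexed by the dominant $\nu\in\Lambda$. The Laplacian $\Delta$ acts on $V_\nu$ by $\lambda_\nu=|\nu+\rho|^2-|\rho|^2$. For each $W$-invariant polynomial $b$, some invariant differential operator acts on every $V_\nu$ by $b(\nu+\rho)$.

Call a simple root $\alpha$ *exceptional* if $\alpha\in\Lambda$. Then all Cartan integers $\langle\alpha,\beta^\vee\rangle$ are even, so $\alpha$ is the long simple root of a component of type $C_n$. Let $\alpha_1,\dots,\alpha_n=\alpha$ be the positive long roots of this component. They lie in $\Lambda$, and the projection of $\Lambda$ to their span lies in $\bigoplus\mathbb Z\alpha_i$. Hence $\Lambda$ and $\Gamma$ split, and $M$ has a factor of type $C_n$. Conversely, every such factor gives an exceptional root. For this factor we put
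$$\delta=\alpha_1^2\cdots\alpha_n^2 .$$

A tensor is a function $f(u,v)$ on $U\times\mathfrak p_0$ with $f(uk,v)=f(u,kv)$ for $k\in K$. Expand it on the flats:
$$f(u\exp y,x)=\sum_{\mu\in\Lambda}f_\mu(u,x)e^{i\mu(y)},\qquad x,y\in\mathfrak a_0 .$$
Since $\Gamma\cap\ker\mu$ is Zariski dense in $\ker\mu$, a tensor of positive order has zero energy exactly when it satisfies

**(Z)** $f_\mu(u,\cdot)$ vanishes on $\ker\mu$, for all $u$ and all $\mu\in\Lambda$.

We also need the weaker condition

**(R)** the same holds for all $\mu$ that are not nonzero multiples of roots.

Both conditions include $f_0=0$.

The operator $X$ on tensors has injective symbol. So Killing tensors of a given order form a finite-dimensional space. Also, every smooth tensor is the sum of a potential tensor and a *solenoidal* one, meaning one orthogonal to all potential tensors.

## 3. Tensor tomography

### 3.1. Covariants

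Let $V$ be a finite-dimensional unitary $U$-module. Let $R=R(V)$ be the space of $K$-equivariant polynomial maps $F:\mathfrak p\to V$, called *covariants*. It is a graded module over the polynomial ring $\mathcal I=\mathbb C[\mathfrak p]^K=\mathbb C[\mathfrak a]^W$. A covariant is determined by its restriction to $\mathfrak a$, which we write as $\sum_{\mu\in\Lambda}F_\mu$ according to weights.

The tensors $\langle\xi,uF(v)\rangle$, with $\xi\in V^*$, span the $U$-finite tensors. The operator $X$ becomes the $\mathcal I$-linear map
$$(XF)(v)=v\cdot F(v).$$
Conditions (Z) and (R) say that $\mu$ divides $F_\mu$ for the relevant $\mu$.

Let $A_2=\{a\in A:a^{2\alpha}=1\text{ for all }\alpha\in\Sigma\}$ and $\widetilde K=K_{\mathbb C}A_2$. The quotient $\widetilde K/K_{\mathbb C}$ is abelian with character group $\Lambda/2\mathbb Z\Sigma$. It acts on $R$ and gives an $X$-stable decomposition
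$$R=\bigoplus_{\chi\in\Lambda/2\mathbb Z\Sigma}R^\chi ,$$
where $F\in R^\chi$ means that $F_\mu=0$ for $\mu\notin\chi$.

An element $v\in\mathfrak p$ is *regular* if $\dim G_v=\dim L$. Equivalently, its centralizer in $\mathfrak p$ has dimension $r$. We use two published results.

**(KR)** By Kostant and Rallis [KR], $\mathbb C[\mathfrak p]=\mathcal I\otimes\mathcal H$, where $\mathcal H$ is graded and $\widetilde K$-stable, and restricts injectively to every regular $\widetilde K$-orbit. Consequently each $R^\chi$ is a graded free $\mathcal I$-module, and any basis of it has linearly independent values at every regular element.

**(N)** Let $E$ be an even nilpotent element in the Lie algebra of a connected reductive group $G$. Let $P=L\exp\mathfrak n$ be its Jacobson–Morozov parabolic. Then $G_E\subset P$, and $GE\cap\mathfrak n=PE$ is dense in $\mathfrak n$. Moreover
$$H^1(G\times_P\mathfrak n,\mathcal O)=0,\qquad \mathbb C[G\times_P\mathfrak n]=\mathbb C[G/G_E]\cong\mathbb C[G/L]$$
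as $G$-modules; see [McG] and [Ja, §8]. Thus evaluation at $E$ identifies the $P$-equivariant polynomial maps $\mathfrak n\to V$ with $V^{G_E}$, and $\dim V^{G_E}=\dim V^L$.

For each positive root $\beta$, choose a root vector $E_\beta\in\mathfrak k_0+i\mathfrak p_0$ such that $(E_\beta,H_\beta,-\theta E_\beta)$ is an $\mathfrak{sl}_2$-triple with $H_\beta\in\mathfrak a$. Let $\mathfrak s_\beta$ be its span. The Cayley transform in $\mathfrak s_\beta$ conjugates $E_\beta$ to an element $e_\beta\in\mathfrak p$.

A suitable positive combination $E$ of the $E_\beta$, $\beta$ simple, lies in such a triple whose semisimple element acts by $2$ on all simple root spaces. So $E$ is even, its Levi subgroup is $L=Z_G(\mathfrak a)$, and $\mathfrak n$ is the sum of the positive root spaces. Its Cayley transform $e=cE$, with $c\in G$, is a regular element of $\mathfrak p$.

### 3.2. The kernel of $X$

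**Lemma 3.1.**

(a) *$X$ is injective on $R^\chi$ for $\chi\neq0$. Its kernel on $R^0$ has a homogeneous basis $\Psi_1,\dots,\Psi_d$, with $d=\dim V^L$, which extends to a homogeneous basis of $R^0$.*

(b) *Let $X\Psi=0$ and let $\alpha$ be simple. Then $\Psi|_{\mathfrak a}$ extends to a $P$-equivariant polynomial map on $\mathfrak a+\mathfrak n$, and to an $\mathfrak s_\alpha$-equivariant polynomial map on $\mathfrak a+\mathfrak s_\alpha$. The second extension agrees with the first, and with $\Psi$, on their common domains.*

*Proof.* The group $P$ acts trivially on $(\mathfrak a+\mathfrak n)/\mathfrak n$. So each graded piece of the ideal of $\mathfrak n$ in $\mathbb C[\mathfrak a+\mathfrak n]$ has a finite $P$-stable filtration whose quotients are graded pieces of $\mathbb C[\mathfrak n]$. By the vanishing in (N), every $P$-equivariant polynomial map $\mathfrak n\to V$ extends equivariantly to $\mathfrak a+\mathfrak n$. Hence there are homogeneous $P$-equivariant maps $\varphi_1,\dots,\varphi_d:\mathfrak a+\mathfrak n\to V$ whose values at $E$ are independent.

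Let $\varphi:\mathfrak a+\mathfrak n\to V$ be any $P$-equivariant polynomial map, homogeneous of degree $k$. For $g\in G$ and regular $x\in\mathfrak a$, put
$$\Psi_\varphi(gx)=\frac1{|W|}\sum_{w\in W}g\dot w^{-1}\varphi(wx),$$
where $\dot w\in K$ represents $w$. This is well defined, because $G_x=L$, $\varphi(\mathfrak a)\subset V^L$, and $Gx\cap\mathfrak a=Wx$.

Since $G=UP$, each summand at $y=gx$ has the form $u\varphi(u^{-1}y)$, with $u\in U$ and $u^{-1}y\in\mathfrak a+\mathfrak n$. Therefore
$$|\Psi_\varphi(y)|\le C|y|^k .$$
In each of $\mathfrak p$, $\mathfrak a+\mathfrak n$ and $\mathfrak a+\mathfrak s_\alpha$, the map $\Psi_\varphi$ is holomorphic on a nonempty Zariski open set. By Riemann's extension theorem it extends to a homogeneous polynomial map on each space. These extensions have the properties in (b). On $\mathfrak p$ we obtain an element of $R^0\cap\ker X$.

Now let $y\to e$ in $\mathfrak p$. Along a subsequence, the element $u$ in each summand converges. Its limit satisfies $u^{-1}e\in(\mathfrak a+\mathfrak n)\cap GE=PE$. Writing $u^{-1}cE=pE$, we get $c\in upG_E$, and hence $u\varphi(u^{-1}e)=c\varphi(E)$. Thus
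$$\Psi_\varphi(e)=c\varphi(E).$$

So the $\Psi_i=\Psi_{\varphi_i}$ are independent at $e$, where all homogeneous invariants of positive degree vanish. By the graded Nakayama lemma they are part of a basis of $R^0$.

Every element of $\ker X$ maps $\mathfrak a$ into $V^L$. So $\ker X$ lies in $R^0$ and has rank at most $d$. It therefore equals the direct summand spanned by the $\Psi_i$. Finally $\sum b_i\Psi_i=\Psi_{\sum b_i\varphi_i}$ for $b_i\in\mathcal I$, which gives (b). ∎

For each $\chi$, fix a graded free complement $R'$ of $\ker X$ in $R^\chi$.

### 3.3. Poles of solutions

**Lemma 3.2.** *Let $\alpha$ be simple and let $b\in\mathcal I$ be the irreducible element vanishing on $\ker\alpha$. Suppose that $H\in R'\setminus bR'$ and $XH\in bR^\chi$. Then $\alpha$ is exceptional and $\chi=\alpha+2\mathbb Z\Sigma$.*

*Proof.* Take a generic $s\in\ker\alpha$ and put $v=s+e_\alpha$. In the connected reductive group $G_s$, the element $e_\alpha$ is conjugate to $E_\alpha$, which is even with Levi subgroup $L$. So $v$ is regular, and its centralizer in $\mathfrak p$ is $\ker\alpha\oplus\mathbb Ce_\alpha$. By (N), $\dim V^{G_v}=d$.

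Put $w=H(v)$. Invariants take the same values at $v$ and $s$. So (KR) shows that $w\neq0$, and, if $\chi=0$, that $w,\Psi_1(v),\dots,\Psi_d(v)$ are independent.

We have $v\cdot w=0$. By the Jordan decomposition, $s$ and $e_\alpha$ both kill $w$. Since $s$ is generic, $\ker\alpha$ kills $w$. Equivariance shows that $\mathfrak k_v$ kills $w$. Hence $\mathfrak g_v$ kills $w$.

Suppose $\chi=0$. We claim that $G_v$ fixes $w$. The group $G_v$ is generated by its identity component and $Z_{G_s}(\mathfrak s_\alpha)$. An element $g$ of the latter centralizes $\mathfrak a$, so $g=ka$ with $k\in Z_{K_{\mathbb C}}(\mathfrak a)$ and $a\in A$. The element $\theta g=ka^{-1}$ also centralizes $\mathfrak s_\alpha$. Hence so does $a^2$, and $a^{2\alpha}=1$. The simple roots are linearly independent, so $a\in A_2\exp(\ker\alpha)$. Therefore $g\in\widetilde K_v\exp(\ker\alpha)$, and this group fixes $w$.

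The same argument applies to the $\Psi_i(v)$. We obtain $d+1$ independent vectors in $V^{G_v}$, a contradiction.

So $\chi\ne0$. The group $A_2\cap\exp(\ker\alpha)$ fixes both $v$ and $w$, so $\chi$ is trivial on it. Hence $\chi$ extends to a character $\mu$ of $A$ that is trivial on $\exp(\ker\alpha)$. Then $\mu\in\Lambda\cap\mathbb R\alpha\subset\mathbb Z\alpha$. As $\chi\neq0$, it is an odd multiple of $\alpha$. Since $2\alpha\in\Lambda$, the lemma follows. ∎

**Proposition 3.3.** *Let $F\in R^\chi$ be homogeneous of degree $m$ and satisfy (R). Suppose $F\notin XR$. Then $\chi=\alpha+2\mathbb Z\Sigma$ for an exceptional root $\alpha$, of type $C_n$ say, and*
$$\delta^NF=XH\quad\text{for some }N\ge1\text{ and }H\in R^\chi\setminus\delta R^\chi. \tag{1}$$
*Moreover:*

(a) *If $F$ satisfies (Z), then $m\ge2n-1$.*

(b) *If $n\ge2$ and $V$ is irreducible, then $V$ lies in a finite set depending only on $M$ and $m$.*

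*Proof.* The polynomial $q(t)=\prod(t-i\mu)$, taken over the nonzero weights of $V$, has coefficients in $\mathcal I$. Since $F_0=0$, we have $q(X)F=0$, so $q(0)F\in XR^\chi$. Thus $bF=XH$ for some nonzero $b\in\mathcal I$ and $H\in R'$. We may assume that no irreducible factor of $b$ divides $H$.

Suppose an irreducible factor of $b$ vanishes at a regular point $s\in\mathfrak a$. We can choose $s$ so that some coordinate of $H$, in a basis of $R'$, is nonzero at $s$. The equations $i\mu H_\mu=bF_\mu$ and (R) give $H_\mu(s)=0$ for every $\mu\ne0$. So $H(s)=0$ if $\chi\neq0$, and $H(s)\in V^L=\operatorname{span}\Psi_i(s)$ if $\chi=0$. Both contradict (KR).

So each irreducible factor of $b$ vanishes on a root hyperplane, and Lemma 3.2 applies to it. Distinct simple roots are incongruent modulo $2\mathbb Z\Sigma$. This proves (1). Note that $H$ is homogeneous and
$$\deg H=m-1+2nN .$$

Let $j$ be the order of vanishing in $t$ of $H(s+te_\alpha)$, for generic $s\in\ker\alpha$. It is finite by (KR). We claim that
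$$\deg H\ge(2n-1)j. \tag{2}$$

The covariant $H\otimes H$ lies in $R^0(V\otimes V)$, and $\delta$ divides $X(H\otimes H)$. By Lemma 3.2 with $\chi=0$, there is $\Psi\in\ker X$, homogeneous of degree $2\deg H$, with
$$\Psi\equiv H\otimes H\pmod\delta .$$
Extend $\Psi$ by Lemma 3.1(b). Since $e_\alpha$ and $E_\alpha$ are conjugate in $\mathfrak s_\alpha$,
$$\Psi(s+tE_\alpha)=t^{2j}w(s)+O(t^{2j+1}),$$
where $w$ is a nonzero polynomial map on $\ker\alpha$. By $A$-equivariance, $w(s)$ has weight $2j\alpha$.

Fix $k<n$ and let $\beta=(\alpha_k-\alpha)/2$, a positive root. Let $\mathfrak n'$ be the sum of the positive root spaces other than that of $\alpha$. For generic $s$, the group $\exp\mathfrak n'$ acts simply transitively on $s+tE_\alpha+\mathfrak n'$. Hence
$$s+tE_\alpha+E_\beta=g(t)(s+tE_\alpha),$$
where $g(t)\in P$ is holomorphic in $t$ and $g(0)=\exp(iE_\beta/\beta(s))$. The coefficient of $t^{2j}$ in $\Psi(s+tE_\alpha+E_\beta)$ is therefore
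$$\exp(iE_\beta/\beta(s))\,w(s).$$
This is polynomial in $s$, and so is each of its weight components. In particular $\beta(s)^{-4j}E_\beta^{4j}w(s)$ is polynomial.

Since $\langle2j\alpha,\beta^\vee\rangle=-4j$, the operator $E_\beta^{4j}$ is injective on the weight space containing $w(s)$. So $\alpha_k^{4j}$ divides $w$, for every $k<n$. Thus $2\deg H-2j\ge4j(n-1)$, which is (2).

By (1), $H|_{\mathfrak a}$ vanishes along $\ker\alpha$ to order at least $2N-1$. If (Z) holds, the order is at least $2N$. Every element of $\mathfrak s_\alpha\cap\mathfrak p_0$ is conjugate into $\mathfrak a_0$ by $\exp(\mathfrak s_\alpha\cap\mathfrak k_0)$, which fixes $s$ and acts unitarily on $V$. So the polynomial $y\mapsto H(s+y)$ on $\mathfrak s_\alpha\cap\mathfrak p$ vanishes at $0$ to at least the same order.

Under (Z) we thus have $j\ge2N$, and (2) gives $m\ge1+(2n-2)N\geq 2n-1$. This proves (a).

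In general $j\ge2N-1$, and (2) gives $(2n-2)N\le m+2n-2$. For $n\ge2$ this bounds $\deg H$. Take $v=s+e_\alpha$ with $s$ generic, and fix $0\ne\xi_0\in V^*$. The functions
$$u\mapsto\langle\xi,uH(v)\rangle\langle\xi_0,uH(v)\rangle=\langle\xi\otimes\xi_0,u\Psi(v)\rangle,\qquad \xi\in V^*,$$
form a space of dimension $\dim V$. They are values of Killing tensors of bounded order, so $\dim V$ is bounded. The centre of $\mathfrak g$ lies in $\ker\alpha$, which kills $H(v)$, so it acts trivially on $V$. This leaves finitely many $V$. ∎

### 3.4. Proof of Theorem B

Suppose $M$ has no factor of type $C_n$ with $2n-1\le m$, and let $f$ have zero energy. Each $U$-isotypic component of the solenoidal part of $f$ is solenoidal and satisfies (Z). By Proposition 3.3 it is potential, hence zero. So $f$ is potential.

For the converse we may assume $M=M_1$, since a counterexample pulls back to one on $M_1\times M'$. Let $m\geq2n-1$. Let $w$ be a nonzero $K$-fixed vector in the spherical representation of highest weight $\alpha_1$, viewed as a constant covariant. The $K$-fixed line is $A_2$-stable and has a nonzero highest weight component, so $w\in R^\chi$ with $\chi=\alpha+2\mathbb Z\Sigma$. Its weights lie in $\chi$ and in the convex hull of $W\alpha_1$, so they are among the $\pm\alpha_i$. Set
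$$F(v)=w\otimes\nabla\delta(v)\otimes v^{\otimes(m-2n+1)},$$
where the factors after the first take values in the adjoint representation. These factors are killed by $X$. On $\mathfrak a$, the gradient $\nabla\delta$ is divisible by every $\alpha_i$. So $F$ has degree $m$ and satisfies (Z).

Since $\prod(X^2+\alpha_i^2)w=0$, we have $\delta w=XH_0$ with $\deg H_0=2n-1$. If $F=XH$, with $H\in R^\chi$, then injectivity of $X$ on $R^\chi$ gives
$$\delta H=H_0\otimes\nabla\delta\otimes v^{\otimes(m-2n+1)} .$$
Both $H_0$ and $\nabla\delta$ have degree less than $\deg\delta$, so neither is divisible by $\delta$. By (KR) both are nonzero at $s+e_\alpha$ for generic $s\in\ker\alpha$. But $\delta$ vanishes there, a contradiction. ∎

### 3.5. Tensors of order two

Write $M=S_1\times\dots\times S_p\times M_0$, where the $S_i$ are spheres of dimension at least two and $M_0$ has no such factor.

**Proposition 3.4.** *Let $h$ be a smooth real solenoidal $2$-tensor.*

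(a) *If $h$ satisfies (R), there is a finite set $\mathcal E\subset\Lambda$ with the following property. Each weight $\mu\in\Lambda$ of each irreducible $V$ contributing to $h$ either lies in $\mathcal E$ or equals $\mu'+j\beta$. Here $\beta$ is the positive root of some $S_i$, $j\in\mathbb Z$, and $\mu'\in\mathcal E$ is orthogonal to $\beta$.*

(b) *If $h$ satisfies (Z), then modulo a smooth potential tensor*
$$h=\sum_ih_i+\zeta,\qquad\zeta=\sum_{i,a}(\omega_{ia}\otimes\kappa_{ia}+\kappa_{ia}\otimes\omega_{ia}). \tag{3}$$
*Here $h_i$ is a $2$-tensor on $S_i$ that is odd under the antipodal map, $\omega_{ia}$ is a coclosed $1$-form on $S_i$, and $\kappa_{ia}$ is a Killing $1$-form on the product of the other factors. The sums are finite.*

*Proof.* The compact group $A_2\cap U$ acts on $M$ by the isometries $uK\mapsto uaK$. This extends the decomposition by $\chi$ to smooth tensors. By Proposition 3.3, only the classes of exceptional roots occur in $h$. The components with $n\ge2$ are $U$-finite, and they vanish under (Z). So we may assume that $M=S\times M'$ and that $h$ belongs to the class of the root of the sphere $S$. In particular $h$ is odd under the antipodal map of $S$.

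For irreducible $V=V_S\otimes V'$ we have $R=R_S\otimes R_{M'}$ and $X=X_S+X'$. Equation (1) gives $X'^kH\equiv(-X_S)^kH\pmod{\delta^N}$. For $k>\deg H$, comparison of degrees in the sphere variables gives $X'^kH\equiv0$. Restriction to the Cartan subspace shows that $\ker X'^k=\ker X'$. Hence $H\in R_S\otimes\ker X'+\delta^NR$, and so
$$F\in XR+R_S\otimes\ker X'. \tag{4}$$
Only finitely many $V'$ carry Killing tensors of order at most two on $M'$. Since $h$ is solenoidal, (a) follows.

To pass from (4) to smooth tensors, write $h=h^0+h^1+h^2$ according to the degree in the sphere velocity. The operator $X'^2$ on $M'$ has injective symbol and kernel $\ker X'$. Let $\mathcal G$ be its generalized inverse, with values orthogonal to the kernel. Put
$$u^0=\mathcal GX'h^0,\qquad u^1=\mathcal GX'(h^1-X_Su^0).$$
These tensors are smooth. On each isotypic component they recover the potential in (4), normalized to be orthogonal to $\ker X'$. Hence $h-X(u^0+u^1)$ is killed by $X'$. It is therefore a finite sum of products of odd tensors on $S$ with Killing tensors on $M'$.

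Under (Z), its part of degree zero in the sphere velocity vanishes. Indeed, this part is constant along the closed geodesics of each $\{x\}\times M'$, and their directions are dense. Finally, the exact parts of the $1$-forms on $S$ can be removed, because $X(\phi\kappa)=(X\phi)\kappa$ when $\kappa$ is Killing. ∎

## 4. Reduction to a second-order problem

Theorem A is trivial for circles, so assume $\dim M\ge2$. For a metric $g$ put $J=d\mathrm{vol}_g/d\mathrm{vol}_{g_0}$. The Laplacian of $g$ is unitarily equivalent to the operator
$$D_g=\nabla^*g^{-1}\nabla+\tfrac14|d\log J|_g^2+\tfrac12\operatorname{div}(g^{-1}d\log J)$$
on $L^2(M,g_0)$. As operators $H^2\to L^2$,
$$D_{g_0+h}=\Delta+B(h)+C(h)+O(\|h\|_{C^2}^3),$$
where
$$B(h)=-\nabla^*h\nabla-\tfrac14(\Delta\operatorname{tr}h),\qquad C(h)=\nabla^*h^2\nabla+\tfrac1{16}|d\operatorname{tr}h|^2+(\text{a function of mean zero}).$$

Let $\Pi_\lambda$ be the projector onto the $\lambda$-eigenspace of $\Delta$, and define $(\Delta-\lambda)^{-1}$ to be zero on that eigenspace. Let $\langle\,\cdot\,\rangle_\nu$ be the trace of the compression of an operator to $V_\nu$, divided by $\dim V_\nu$. For a multiplication operator this is the mean of the function. Put
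$$T_\nu(k)=\langle\nabla^*k\nabla\rangle_\nu,\qquad Q_\nu(h)=\big\langle C(h)-B(h)(\Delta-\lambda_\nu)^{-1}B(h)\big\rangle_\nu .$$
The number $T_\nu(k)$ depends only on the $U$-average $\bar k$. The operator $\nabla^*\bar k\nabla$ is scalar on each $V_\nu$, so the $T_\nu$ separate invariant tensors.

**Definition.** A smooth real $2$-tensor $h$ is *admissible* if, for some smooth real $2$-tensor $k$,
$$\Pi_\lambda B(h)\Pi_\lambda=0\ \text{ for all }\lambda,\qquad Q_\nu(h)=T_\nu(k)\ \text{ for all }\nu. \tag{5}$$

**Lemma 4.1.** *If Theorem A fails, there is a nonzero solenoidal admissible tensor.*

*Proof.* There are metrics isospectral but not isometric to $g_0$ that converge to $g_0$ in $C^\infty$. We use the slice theorem [Eb] in its usual affine form. After applying diffeomorphisms, these metrics are $g_0+h_i$, with $h_i\ne0$ solenoidal and $h_i\to0$ in $C^\infty$.

Fix an eigenvalue $\lambda$. The kernel of $D_{g_0+h_i}-\lambda$ has dimension $\operatorname{rank}\Pi_\lambda$. So for large $i$ the Schur complement of this operator on the range of $\Pi_\lambda$ is zero. Expanding it gives
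$$\Pi_\lambda\big(B(h_i)+C(h_i)-B(h_i)(\Delta-\lambda)^{-1}B(h_i)\big)\Pi_\lambda=O_\lambda(\|h_i\|_{C^2}^3). \tag{6}$$
In particular $T_\nu(\bar h_i)=Q_\nu(h_i)+O_\nu(\|h_i\|^3_{C^2})$. Finitely many $T_\nu$ separate the invariant tensors, so
$$|\bar h_i|\le C\|h_i\|_{C^2}^2. \tag{7}$$

For $j\ge3$, the heat invariant $a_j(g)$ is a nonzero constant times
$$\int_M\Big((j^2-j-1)|\nabla^{j-2}\mathrm{Scal}|^2+2|\nabla^{j-2}\mathrm{Ric}|^2+\cdots\Big).$$
The omitted terms have weight $2j$ and at least three curvature factors [Gi, BGØ]. Expand $a_j(g_0+h)-a_j(g_0)$ in $h$.

- The linear term is $U$-invariant, so it is $O(|\bar h|)$.
- The linearized Ricci operator together with the divergence has injective symbol. So on solenoidal tensors the quadratic term is, up to a fixed sign, at least $c\|h\|_{H^j}^2-C\|h\|_{H^{j-1}}^2$.
- The remainder is at least cubic in $h$, with at most $2j$ derivatives in each term. Integrate by parts until no factor has more than $j$ derivatives. The remainder is then $O(\|h\|_{C^j}\|h\|_{H^j}^2)$.

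Take $j>\frac12\dim M+3$. The equality $a_j(g_0+h_i)=a_j(g_0)$, together with (7) and Sobolev embedding, gives $\|h_i\|_{H^j}\le C_j\|h_i\|_{H^{j-1}}$ for large $i$. By interpolation, $\|h_i\|_{H^j}\le C_j'\varepsilon_i$, where $\varepsilon_i=\|h_i\|_{L^2}$.

Along a subsequence, $h_i/\varepsilon_i\to h$ in $C^\infty$, and by (7) also $\bar h_i/\varepsilon_i^2\to k$. The tensor $h$ is solenoidal and has norm one. Equation (6) gives (5). ∎

It remains to prove that **every admissible tensor is potential**.

Let $h,k$ satisfy (5). Put $g_\varepsilon=g_0+\varepsilon h+\varepsilon^2k$, $B=B(h)$ and $C=C(h)+B(k)$. Then $D_{g_\varepsilon}=\Delta+\varepsilon B+\varepsilon^2C+O(\varepsilon^3)$.

**Lemma 4.2.**

(a) *Adding a potential tensor preserves admissibility.*

(b) *Let $B_{ab}$ be the matrix of $B$ in an orthonormal eigenbasis of $\Delta$. For every Schwartz function $\phi$,*
$$\sum_{a,b}|B_{ab}|^2\frac{\phi(\lambda_a)-\phi(\lambda_b)}{\lambda_a-\lambda_b}+2\operatorname{tr}(C\phi(\Delta))=0, \tag{8}$$
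*where the quotient means $\phi'(\lambda_a)$ if $\lambda_a=\lambda_b$.*

(c) *The heat invariants of $g_\varepsilon$ are constant up to $O(\varepsilon^3)$.*

*Proof.* (a) Pull $g_\varepsilon$ back by the time-$\varepsilon$ flow of a vector field. Let $Y$ be its Lie derivative on half-densities. Then $B$ and $C$ are replaced by $B+[Y,\Delta]$ and $C+[Y,B]+\frac12[Y,[Y,\Delta]]$. The block $\Pi_\lambda B\Pi_\lambda$ is unchanged. A direct expansion shows that $\Pi_\lambda(C-B(\Delta-\lambda)^{-1}B)\Pi_\lambda$ changes by $[\Pi_\lambda Y\Pi_\lambda,\Pi_\lambda B\Pi_\lambda]=0$.

(b) For compactly supported $\phi$, multiply the second equation of (5) by $\phi(\lambda_\nu)\dim V_\nu$, sum over $\nu$, and symmetrize. The left side of (8) is continuous in the Schwartz topology, because $\sum_b|B_{ab}|^2=O(1+\lambda_a^2)$.

(c) The first derivative of $\operatorname{tr}e^{-tD_{g_\varepsilon}}$ at $\varepsilon=0$ vanishes by (5). The second derivative is the left side of (8), with $\phi(\lambda)=-te^{-t\lambda}$ for $\lambda\geq0$. The heat expansion may be differentiated with respect to $\varepsilon$. ∎

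By (a) we may assume that $h$ is solenoidal. Put
$$p_\mu(x)=\int_U|h_\mu(u,x)|^2\,du .$$
These are nonnegative quartic forms on $\mathfrak a_0$. Their coefficients decrease rapidly in $\mu$, and $p_{w\mu}(wx)=p_\mu(x)$ for $w\in W$.

Let $\Phi_t$ be the geodesic flow. For $v\in\mathfrak a_0\setminus0$, let $Z_v$ be the $U$-orbit of $v/|v|$ in the unit tangent bundle. If $|v|=1$, then
$$\operatorname{mean}_{Z_v}\big(h\cdot h\circ\Phi_t\big)=\sum_\mu p_\mu(v)e^{it\mu(v)}. \tag{9}$$

## 5. Regular closed geodesics

**Proposition 5.1.** *The tensor $h$ satisfies (R).*

*Proof.* **Step 1: the wave trace.** Let $\Omega=(\Delta+1)^{1/2}$, with eigenvalues $\omega_a$. Let $\dot\Omega$ be the derivative of $(D_{g_\varepsilon}+1)^{1/2}$ at $\varepsilon=0$. It is a classical pseudodifferential operator of order one, with matrix $B_{ab}/(\omega_a+\omega_b)$.

Apply (8) to Schwartz functions of $\Omega$ and take the Fourier transform. As distributions in $t$,
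$$\operatorname{tr}(A_te^{-it\Omega})=0,\qquad A_t=2C-iB\int_0^te^{-is\Omega}\dot\Omega e^{is\Omega}\,ds .$$
By Egorov's theorem, $A_t$ is a smooth family of classical operators of order three. On the unit bundle, its principal symbol is a nonzero constant times $h\int_0^th\circ\Phi_{-s}\,ds$.

For $\ell>0$, the fixed set of $\Phi_\ell$ is the disjoint union of the $Z_v$ with $v\in\Gamma\cap\overline{\mathcal C}$ and $|v|=\ell$. It is clean, because periodic Jacobi fields on $M$ are restrictions of Killing fields [Su].

We use the Duistermaat–Guillemin formula [DG, Theorem 4.5], with a pseudodifferential factor inserted in the standard way. It says that the singularity of $\operatorname{tr}(A_te^{-it\Omega})$ at $\ell$ is a sum over the components $Z_v$. The term of $Z_v$ has an amplitude of order $\operatorname{ord}A_t+(\dim Z_v-1)/2$. Its leading coefficient is a Maslov factor times the integral of the principal symbol of $A_\ell$ against a canonical density. That density is $U$-invariant. So the coefficient is $c_v$ times the mean of the symbol over $Z_v$, with $c_v$ independent of $A_t$.

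The dimension of $Z_v$ is $2\dim M-r$ for $v\in\mathcal C$, and is smaller on the walls. For $v\in\mathcal C$ we claim that
$$c_v=c(\ell)\,\sigma(v)\varpi(v),\qquad\sigma(v)=e^{-i\rho(v)},\quad\varpi=\prod_{\alpha>0}\alpha^{m_\alpha},\quad c(\ell)\ne0 .$$

To see this, apply the formula to an invariant operator of order zero whose symbol is $1$ near $Z_v$ and is supported close to $Z_v$. Such an operator is a product of smooth cutoff functions of the operators $D\Omega^{-\operatorname{ord}D}$, where $D$ corresponds to a real homogeneous generator of $\mathcal I$. Up to a smooth function, the trace is
$$\sum_{x\in\rho+\Lambda}a(x)d(x)e^{-it(|x|^2-|\rho|^2+1)^{1/2}} .$$
Here $a$ is a symbol of order zero supported in a narrow cone about $v$. The polynomial $d$ is given by $d(\nu+\rho)=\dim V_\nu$, and by Weyl's formula its leading term is a positive multiple of $\varpi$.

Poisson summation turns this into a sum over $v'\in\Gamma$ of integrals with phase $x(v')-t|x|$, multiplied by $\sigma(v')$. Only $v'=v$ contributes a singularity at $\ell$. Stationary phase on the unit sphere of $\mathfrak a_0$ gives the claimed coefficient.

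By (9), the mean of the symbol of $A_\ell$ over $Z_v$ is a nonzero constant, depending only on $\ell$, times $\sum_{\mu(v)=0}p_\mu(v)$. We conclude that for every $\ell>0$,
$$\sum_{v\in\Gamma\cap\mathcal C,\ |v|=\ell}\sigma(v)\varpi(v)\sum_{\mu:\,\mu(v)=0}p_\mu(v)=0. \tag{10}$$
Since $4\rho\in\Lambda$, the character $\sigma$ of $\Gamma$ has order dividing four.

**Step 2: excluding cancellation.** There is a positive definite integer-valued quadratic form $q$ on $\Gamma$ that is constant on each set $\{v\in\Gamma:|v|=\ell\}$. Indeed, write $|v|^2=\sum t_iq_i(v)$, where the $q_i$ are rational forms and the $t_i$ are linearly independent over $\mathbb Q$. Replace the $t_i$ by nearby rationals and clear denominators.

Write $\mathbf e(z)=e^{2\pi iz}$. Let $\Gamma_\mu=\Gamma\cap\ker\mu$, of rank $s$. In a basis of $\Gamma_\mu$, write $q(v)=\frac12v^TS_\mu v$ and $\sigma(v)=\mathbf e(\psi\cdot v)$, with $\psi\in\frac14\mathbb Z^s$. For $4\mid N$, let $\gamma_\mu(N)$ be the mean of the periodic function $\sigma(v)\mathbf e(q(v)/N)$ on $\Gamma_\mu$. The classical reciprocity formula for Gauss sums (see [DT]) states that
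$$\gamma_\mu(N)=\frac{e^{i\pi s/4}}{N^{s/2}\sqrt{\det S_\mu}}\sum_{w\in\mathbb Z^s/S_\mu\mathbb Z^s}\mathbf e\Big(-\tfrac N2(w+\psi)^TS_\mu^{-1}(w+\psi)\Big).$$
The sum has $\det S_\mu$ terms, and all equal $1$ when $N$ is sufficiently divisible. Therefore
$$|N^{s/2}\gamma_\mu(N)|\le\sqrt{\det S_\mu}=O(1+|\mu|),\qquad N^{s/2}\gamma_\mu(N)\to e^{i\pi s/4}\sqrt{\det S_\mu}, \tag{11}$$
where the limit is taken along $N=j!$.

Multiply (10) by $\mathbf e(q(v)/N)$ and sum over $\ell\le T$. As $T\to\infty$ with $N$ fixed, the contribution of $\mu$ is
$$T^{s+\deg\varpi+4}\big(\gamma_\mu(N)I_\mu+o(1)\big),\qquad I_\mu=\frac1{\operatorname{covol}\Gamma_\mu}\int_{\ker\mu\,\cap\,\mathcal C\,\cap\{|x|\le1\}}\varpi\,p_\mu\ \ge0 .$$
For $T\geq1$ it is also bounded by $CT^{s+\deg\varpi+4}\|p_\mu\|$, uniformly in $\mu$.

The term $\mu=0$ has $s=r$, and all others have $s=r-1$. Choosing $N$ with $\gamma_0(N)\ne0$ gives $I_0=0$, so $p_0=0$. If $r=1$, this proves (R).

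If $r\ge2$, dominated convergence now gives $\sum_{\mu\ne0}\gamma_\mu(N)I_\mu=0$. By (11) and dominated convergence again,
$$\sum_{\mu\ne0}\sqrt{\det S_\mu}\;I_\mu=0 .$$
So every $I_\mu$ is zero. Hence $p_\mu$ vanishes on $\ker\mu$ whenever this hyperplane meets $\mathcal C$. If $\mu$ is not a multiple of a root, some $W$-conjugate of $\ker\mu$ meets $\mathcal C$. This proves (R). ∎

## 6. Singular closed geodesics

**Proposition 6.1.** *The tensor $h$ satisfies (Z).*

*Proof.* Apply Proposition 3.3 to the components of $h$. Equation (1) shows that $\mu$ divides $F_\mu$ unless $\mu$ is a multiple of one of the $\alpha_i$. By $W$-symmetry, it therefore suffices to show that $p_{j\alpha}$ vanishes on $\ker\alpha$ for each exceptional $\alpha$ and each $j\in\mathbb Z$. This is trivial if $r=1$, so let $r\ge2$.

Choose a unit vector $v\in\overline{\mathcal C}\cap\ker\alpha$ with $\mu(v)\ne0$ for all $\mu\in\Lambda\setminus\mathbb Z\alpha$. The rays through such vectors are dense in this wall. For $\tau\to\infty$, choose $\nu\in\Lambda$ with
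$$\nu\perp\alpha,\qquad\nu=\tau v+O(\tau^{1/4}).$$
For large $\tau$ it is dominant. Let $b_\mu$ be the squared Hilbert–Schmidt norm of the block $V_\nu\to V_{\nu+\mu}$ of $B$, divided by $\dim V_\nu$. Set $b_\mu=0$ if $\nu+\mu$ is not dominant. Put
$$d_\mu=\lambda_{\nu+\mu}-\lambda_\nu=2\langle\mu,\nu+\rho\rangle+|\mu|^2 .$$
The operators $B$ and $C$ have order two. With (5) this gives
$$\sum_\mu b_\mu=O(\tau^4),\qquad\sum_{d_\mu\ne0}\frac{b_\mu}{d_\mu}=\langle C\rangle_\nu=O(\tau^2). \tag{12}$$

The highest weights in a tensor product are the highest weight of one factor plus weights of the other. So $b_\mu\neq0$ only for the weights $\mu$ described in Proposition 3.4(a). Approximating $h$ in $C^2$ by $U$-finite tensors, we also get
$$\lim_{T\to\infty}\limsup_{\tau\to\infty}\ \tau^{-4}\sum_{|\mu|>T}b_\mu=0. \tag{13}$$

We claim that $\nu$ can be chosen so that
$$\inf\{|d_\mu|:b_\mu\ne0,\ \mu\notin\mathbb Z\alpha\}\to\infty. \tag{14}$$
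For each fixed $\mu\notin\mathbb Z\alpha$ we have $|d_\mu|\asymp\tau$. It remains to treat the infinite families $\mu'+j\beta$, where $\beta$ belongs to a sphere factor. For these, $d_\mu=d_{\mu'}+d_{j\beta}$ and $d_{\mu'}=O(\tau)$.

Suppose $\beta\ne\alpha$. Then $\langle\nu,\beta\rangle\asymp\tau$, so $|d_{j\beta}|\ge c\tau|j|$ whenever $\nu+\mu$ is dominant. This handles all but finitely many $j$.

Suppose $\beta=\alpha$ and $\mu'\ne0$. Then $j\geq 0$, and $d_{j\alpha}$ is the $j$-th distinct eigenvalue of the sphere. Such eigenvalues of size $\asymp\tau$ are spaced at least $c\tau^{1/2}$ apart. Fix $\eta\in\Lambda\cap\alpha^\perp$ that is not orthogonal to any of the finitely many $\mu'\neq0$ concerned. Replace $\nu$ by $\nu+t\eta$, where $t$ is an integer in $[0,\tau^{1/4}]$. Each $d_{\mu'}$ then runs through an arithmetic progression with a fixed nonzero step. Only $O(\tau^{1/8})$ values of $t$ give $|d_{\mu'}+d_{j\alpha}|\le\tau^{1/8}$ for some $\mu'$ and $j$. Choosing any other value proves (14).

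Now consider $\mu=j\alpha$. For $j<0$ the weight $\nu+j\alpha$ is not dominant, and $b_0=0$ by (5). For $j>0$, the number $d_{j\alpha}=2j\langle\alpha,\rho\rangle+j^2|\alpha|^2$ is positive and independent of $\tau$. By (12) and (14),
$$\sum_{j>0}b_{j\alpha}/d_{j\alpha}=o(\tau^4).$$
All terms are nonnegative. Hence
$$b_{j\alpha}=o(\tau^4)\quad\text{for every }j\in\mathbb Z. \tag{15}$$

On pseudodifferential operators of order zero, any limit of the states $\langle\,\cdot\,\rangle_\nu$ is a $U$-invariant probability measure on the unit bundle. Testing on invariant operators shows that it integrates every $b\in\mathcal I$ to $b(v)$. So it is the invariant measure on $Z_v$. Egorov's theorem and (9) now give
$$\tau^{-4}\sum_\mu b_\mu e^{-it(\omega_{\nu+\mu}-\omega_\nu)}=\tau^{-4}\langle e^{it\Omega}Be^{-it\Omega}B\rangle_\nu\longrightarrow\sum_\mu p_\mu(v)e^{it\mu(v)} .$$

Pass to a subsequence along which each $\tau^{-4}b_\mu$ has a limit $b^\infty_\mu$. Since $\omega_{\nu+\mu}-\omega_\nu\to\mu(v)$, the left side tends to $\sum b_\mu^\infty e^{-it\mu(v)}$, by (13). Take the mean over $t\in\mathbb R$ of the two limits. By (15),
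$$\sum_jp_{j\alpha}(v)=\sum_jb^\infty_{j\alpha}=0 .$$
So each $p_{j\alpha}$ vanishes at $v$, and hence on $\ker\alpha$. ∎

If $M$ has no sphere factor, Theorem B now shows that $h$ is potential, and Theorem A follows.

## 7. Sphere factors

The next lemma is an infinitesimal version of Tanno's theorem.

**Lemma 7.1.** *On a round sphere $S^d$, $d\ge2$, every admissible tensor is potential.*

*Proof.* Normalize the curvature to $1$, and write $\wedge$ for the Kulkarni–Nomizu product. Let $\mathcal T$ be the derivative at $\varepsilon=0$ of $\mathrm{Rm}(g_\varepsilon)-\frac12g_\varepsilon\wedge g_\varepsilon$. Let $\mathcal R$ and $\mathcal S$ be its Ricci and scalar contractions.

The first three heat invariants are nonzero multiples of
$$\mathrm{vol},\qquad\int\mathrm{Scal},\qquad\int\big(5\,\mathrm{Scal}^2-2|\mathrm{Ric}|^2+2|\mathrm{Rm}|^2\big).$$
Expand the third about constant curvature. Its constant and linear terms are combinations of the first two. So Lemma 4.2(c) gives
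$$\mathcal Q(h):=5\|\mathcal S\|^2-2\|\mathcal R\|^2+2\|\mathcal T\|^2=0 .$$
Potential tensors have $\mathcal T=0$. Modulo these, $h$ is the sum of a transverse traceless tensor and a conformal tensor.

*Transverse traceless $h$.* Put $c_{jkl}=\nabla_kh_{jl}-\nabla_lh_{jk}$. Then
$$\mathcal T_{ijkl}=-\tfrac12(\nabla_ic_{jkl}-\nabla_jc_{ikl})-\tfrac12(g_0\wedge h)_{ijkl},\qquad\nabla^kc_{jkl}=-(\nabla^*\nabla+d)h_{jl}.$$
So $\mathcal R=\frac12(\nabla^*\nabla+2)h$, which is transverse traceless, and $\mathcal S=0$. The Bianchi identity gives $\nabla^i\mathcal T_{ijkl}=\nabla_k\mathcal R_{jl}-\nabla_l\mathcal R_{jk}$. Integrating by parts twice,
$$\|\mathcal T\|^2=2\langle\mathcal R,(\nabla^*\nabla+d-1)h\rangle\ge2\|\mathcal R\|^2 .$$
Thus $\mathcal Q(h)>0$ unless $h=0$.

*Conformal $h=2\phi g_0$, with $\Delta\phi=\lambda\phi$.* Here $\mathcal S=2(d-1)(\lambda-d)\phi$, and the trace-free part of $\mathcal R$ is that of $-(d-2)\nabla^2\phi$. Bochner's formula gives
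$$\|\mathcal R\|^2=\tfrac1d\|\mathcal S\|^2+(d-2)^2\tfrac{d-1}d\lambda(\lambda-d)\|\phi\|^2 .$$
If $\lambda=d$, then $h$ is potential. Otherwise $\lambda=0$ or $\lambda\ge2d+2$, and in both cases $\|\mathcal R\|^2\le\|\mathcal S\|^2$. So $\mathcal Q(h)\ge3\|\mathcal S\|^2>0$ for $\phi\neq0$.

Different eigenspaces are $\mathcal Q$-orthogonal, by invariance. For conformal $h$ we have $\mathcal T=g_0\wedge a$, where $a$ is a combination of $\nabla^2\phi$ and $\phi g_0$. So conformal and transverse traceless tensors are also $\mathcal Q$-orthogonal. Hence $\mathcal Q$ vanishes only on potential tensors. ∎

**Proof of Theorem A.** Let $h$ be admissible. By Lemma 4.2(a) and Propositions 6.1 and 3.4(b), we may assume that $h=\sum h_i+\zeta$ as in (3).

Consider $\nu$ such that $V_\nu$ consists of functions on a single one of the factors $S_1,\dots,S_p,M_0$. The tensor $\zeta$ has zero diagonal blocks, and so is traceless. The vector fields $\omega_{ia}^\sharp$ and $\kappa_{ia}^\sharp$ commute and are divergence free. Hence $B(\zeta)=2\sum\omega_{ia}^\sharp\kappa_{ia}^\sharp$, and this operator kills $V_\nu$. The tensors $h_i\zeta+\zeta h_i$ also have zero diagonal blocks. Therefore (5) becomes
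$$Q_\nu\Big(\sum_ih_i\Big)=T_\nu(k-\zeta^2). \tag{16}$$

Let $V_\nu$ consist of functions on $S_i$. Since $g_0+\varepsilon\sum h_j$ is a product metric, the left side of (16) equals $Q_\nu(h_i)$ computed on $S_i$. The right side is $c_i\lambda_\nu$ for a constant $c_i$, because every invariant $2$-tensor on a sphere is a multiple of the metric. The first condition in (5) holds on $S_i$ because $h_i$ is odd. So $h_i$ is admissible on $S_i$, and it is potential by Lemma 7.1.

By Lemma 4.2(a) we may now take $h=\zeta$, with a new $k$. Equation (16) says that $T_\nu(k-\zeta^2)=0$ for all $\nu$ belonging to a single factor. So the diagonal blocks of the $U$-average of $k-\zeta^2$ vanish, and
$$\int_M\operatorname{tr}k=\int_M|\zeta|^2 .$$
On the other hand, the volume of $g_0+\varepsilon\zeta+\varepsilon^2k$ is constant to second order by Lemma 4.2(c). This gives
$$\int_M\operatorname{tr}k=\tfrac12\int_M|\zeta|^2 .$$
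Hence $\zeta=0$.

Every admissible tensor is therefore potential, and a solenoidal one is zero. By Lemma 4.1, Theorem A holds. ∎
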